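# Self-concordant inclusions over polyhedra: generalized Newton methods with doubly logarithmic complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study maximal monotone inclusions over a polyhedron with $\nu$ inequalities. The path-following method of Tran-Dinh, Sun and Lu finds an $\varepsilon$-solution in $\mathcal O(\sqrt\nu\ln(1/\varepsilon))$ generalized Newton steps. We prove that $\mathcal O(\nu^{3/2}\ln(\nu\ln(1/\varepsilon)))$ inexact steps suffice. The bound is global and needs no smoothness, strict complementarity or error bound. The double logarithm is necessary for reaching the central path. A second scheme also bounds the work between steps, and has total cost $(\ln\ln(1/\varepsilon))^{\mathcal O(\ln 2\nu)}$. As an application, we solve strictly feasible semidefinite programs to relative accuracy $\varepsilon$ in randomized quasi-polynomial time on a Turing machine, with no bound on the size of the solution.

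## 1 Introduction

### 1.1 Problem statement

We consider the following problem:
$$\text{Find } z^\star \text{ such that } 0\in\mathcal A(z^\star)+\mathcal N_{\mathcal Z}(z^\star),\qquad \mathcal Z:=\{z\in\mathbb R^n\mid Bz\ge b\}.\tag{1}$$
Here $\mathcal A$ is maximally monotone, $\mathcal N_{\mathcal Z}$ is the normal cone, and $B\in\mathbb R^{\nu\times n}$ has full column rank. The set $\mathcal Z$ carries the $\nu$-self-concordant barrier $F(z):=-\sum_i\ln(Bz-b)_i$. For $t>0$, the central point $z_t^\star$ solves
$$0\in t\nabla F(z_t^\star)+\mathcal A(z_t^\star).\tag{2}$$

Tran-Dinh, Sun and Lu [1] track these points by generalized Newton steps, each of which evaluates one scaled resolvent of $\mathcal A$. Starting near the path at $t_0$, they reach accuracy $\varepsilon$ in $\mathcal O(\sqrt\nu\ln(\sqrt\nu t_0/\varepsilon))$ steps. Every additional digit therefore has the same price.

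We search directly for the last point of the path. The logarithm of its slack vector lies in a cube of side about $\ln(t_0/\varepsilon)$, and it suffices to locate it within a constant distance. Only $\mathcal O(\nu\ln(\nu\ln(t_0/\varepsilon)))$ bits are thus unknown. We show that $\mathcal O(\sqrt\nu)$ suitably placed Newton steps reveal one of them.

### 1.2 Three problem classes

Problem (1) includes:

- **Nonsmooth convex programs** $\min_{z\in\mathcal Z}g(z)$, with $\mathcal A=\partial g$. A step is a scaled proximal operation on $g$.
- **Convex-concave saddle-point problems** over a product of polyhedra. A step solves a quadratically regularized problem without the polyhedral constraints.
- **Monotone nonlinear complementarity problems**, with $\mathcal Z=\mathbb R^n_+$.

### 1.3 Our contributions

(a) (*Iteration complexity*) For every maximally monotone $\mathcal A$, the number of Newton steps is doubly logarithmic in $1/\varepsilon$ (Theorem 1). This improves the order of the bound in [1] once $\ln(t_0/\varepsilon)$ exceeds $\nu\ln\nu$, and the improvement in the dependence on $\ln(1/\varepsilon)$ is exponential.

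(b) (*Total work*) A recursive scheme has total cost $(\ln\ln(t_0/\varepsilon))^{\mathcal O(\ln2\nu)}$. For each fixed $\vartheta>0$, its cost is also polynomial in $\nu$ times $\ln^\vartheta(t_0/\varepsilon)$ (Theorem 2).

(c) (*Lower bound*) No deterministic resolvent method reaches the central path with $o(\ln\ln(t_0/\varepsilon))$ calls, even for $\nu=1$ (Theorem 3).

(d) (*Special instance*) The recursive scheme gives a quasi-polynomial algorithm for semidefinite programs whose solutions may have exponentially many digits (Theorem 4).

These are complexity results. The scheme in (a) bounds only the number of Newton steps, and the constants in (b) and (d) are very large.

### 1.4 Outline of the paper

Section 2 defines the steps and the solution concept. Section 3 gives the two schemes and the lower bound. Section 4 treats semidefinite programs, and Section 5 discusses earlier work. All proofs are in Section 6.

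## 2 Preliminaries: centered pairs and generalized Newton steps

Products, quotients, logarithms and exponentials of vectors are taken componentwise. We write $\mathbf 1$ for the all-one vector and $\|\cdot\|$ for the Euclidean norm.

### 2.1 Centered pairs

A *pair* is $(x,y)\in\mathbb R^\nu\times\mathbb R^\nu$ such that $x=Bw-b$ and $B^\top y\in\mathcal A(w)$ for some $w$. By monotonicity, any two pairs satisfy
$$\langle x-x',y-y'\rangle\ge0.\tag{3}$$
The central point gives the pair $(x_t^\star,t/x_t^\star)$, where $x_t^\star:=Bz_t^\star-b$. A pair is *$t$-centered* if $x>0$ and $\|xy/t-\mathbf 1\|\le1/4$.

As in [1], a point $w\in\operatorname{int}\mathcal Z$ is an *$\varepsilon$-solution* if some $a\in\mathcal A(w)$ has $\|a\|_w^*:=\langle\nabla^2F(w)^{-1}a,a\rangle^{1/2}\le\varepsilon$.

### 2.2 Generalized Newton steps

Let $v\in\mathbb R^\nu$ be positive, $t>0$, $V:=\operatorname{diag}(v)$ and $Q:=B^\top V^{-2}B$. A *Newton step at $(v,t)$* returns $w$ and $\zeta$ with
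$$\zeta\in tB^\top V^{-2}(Bw-b-2v)+\mathcal A(w),\qquad\langle Q^{-1}\zeta,\zeta\rangle^{1/2}\le t\delta,\qquad\delta:=10^{-3}.\tag{4}$$
Its *direction* is $d:=(Bw-b)/v-\mathbf 1$. The exact step, with $\zeta=0$, is a scaled resolvent of $\mathcal A$. It exists and is unique, and we denote its direction by $\bar d$.

If $v=Bz-b$, then (4) is the inexact step of [1] at $z$. This is always the case for $\mathcal Z=\mathbb R^n_+$. For other polyhedra we also allow vectors $v$ that are not slack vectors, which leaves the form of the subproblem unchanged.

**Lemma 1.**

(a) If $(x,y)$ is $t$-centered, then its point $w$ is a $(\sqrt\nu+1)t$-solution. Moreover, $\langle B^\top y,w-z\rangle\le\frac54\nu t$ for all $z\in\mathcal Z$.

(b) Every step satisfies $\|d-\bar d\|\le\delta$. If $\|d\|\le2/5$, the step yields a $t$-centered pair.

(c) If $(x,y)$ is $t_0$-centered, $\tau\le t_0$, and $z_\tau^\star$ exists, then $\|\ln x-\ln x_\tau^\star\|_\infty\le\ln(3\nu t_0/\tau)$.

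For $\mathcal A=\partial g$, the second inequality in (a) bounds the objective error.

## 3 Generalized Newton methods with doubly logarithmic complexity

### 3.1 Fundamental assumption and a key estimate

Fix $\tau:=\varepsilon/(\sqrt\nu+1)$. By Lemma 1(a), it suffices to find a $\tau$-centered pair.

**Assumption A.** The central point $z_\tau^\star$ exists. We are given $p_0\in\mathbb R^\nu$ and $R\ge3$ such that $c:=\ln x_\tau^\star$ satisfies $\|c-p_0\|_\infty\le R$.

Existence of the central path is also assumed in [1], where sufficient conditions are given. From a $t_0$-centered pair, Lemma 1(c) supplies $p_0$ and $R=\mathcal O(\ln(3\nu t_0/\tau))$. Any other starting point may be used as well, so no separate initial phase is needed.

For $p\in\mathbb R^\nu$ and $\kappa\ge1$, the *step at $[p,\kappa]$* is the Newton step at $(v,t)=(\kappa e^p,\kappa^2\tau)$. Define
$$\Psi(u):=\sum_{i=1}^\nu(2\cosh u_i-2),\qquad\omega_\kappa:=\nu(\kappa+\kappa^{-1}-2)\le\nu\kappa .$$

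**Lemma 2.** Let $u:=c-p$. The step at $[p,\kappa]$ satisfies
$$\langle\bar d,\nabla\Psi(u)\rangle\ge\Psi(u)-\omega_\kappa+\kappa\|\bar d\|^2.\tag{5}$$
Also $\|\nabla\Psi\|^2\le\Psi^2+4\Psi$. If $\kappa=1$ and $\Psi(u)\le1/100$, then $\|d\|\le2/5$.

Inequality (5) holds however far $p$ is from $c$. Each step thus gives a computable constraint on the unknown vector $c$.

### 3.2 A localization scheme

Let $\omega_0:=1/1600$, and let $\mathbb E$ denote the average over $c'$ uniformly distributed in the current set $K$.

**Algorithm 1.** Set $K:=\{c'\mid\|c'-p_0\|_\infty\le R+1\}$ and repeat the following.

1. Choose $p\in\mathbb R^\nu$ and $\omega\ge\omega_0$ minimizing $\mathbb E\ln(\Psi(c'-p)+\omega)-\frac14\ln\omega$. Put
$$\theta(c'):=\frac{\omega}{\Psi(c'-p)+\omega},\qquad g(c'):=\frac{\nabla\Psi(c'-p)}{\Psi(c'-p)+\omega}.$$
2. If $\omega=\omega_0$, take the step at $[p,1]$. If $\|d\|\le2/5$, stop. Otherwise delete from $K$ all $c'$ with $\theta(c')\ge1/8$.
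3. If $\omega>\omega_0$, take the step at $[p,\kappa]$, where $\omega_\kappa=\omega$. Put $\lambda:=\|d\|/\sqrt\nu$ and delete from $K$ all $c'$ with
$$\langle d,g(c')\rangle<h(c'):=0.95-2\theta(c')+\tfrac12\theta(c')\lambda^2-0.04\lambda .$$

**Theorem 1.** Under Assumption A, Algorithm 1 returns a $\tau$-centered pair after at most
$$1+220\,\nu^{3/2}\ln\big(10^5\nu(R+1)\big)$$
Newton steps. In particular, from a $t_0$-centered pair with $t_0\ge16\varepsilon$, it finds an $\varepsilon$-solution of (1) in
$$\mathcal O\big(\nu^{3/2}\ln(\nu\ln(t_0/\varepsilon))\big)$$
Newton steps.

### 3.3 A recursive scheme

Step 1 of Algorithm 1 needs integrals over a nonconvex set. We now avoid them, using a search that we state abstractly for later reuse.

A *slot* is $j=(i,h)$ with $1\le i\le\nu$ and $h\in\{\pm1\}$. Each slot has a hidden real number $\alpha_j$. Define
$$u_j(p):=\alpha_j-hp_i,\qquad m(p):=\max_ju_j(p),\qquad\mathcal V(p,W):=\{j\mid u_j(p)\ge m(p)-W\}.$$
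A vector $\xi\in\{\pm1\}^\nu$ is *correct* on a set of slots if $\xi_i=h$ for every $(i,h)$ in the set. A *probe* at $p$ either halts the whole computation or returns a vector that is correct on $\mathcal V(p,1)$.

The search uses positive slot weights $a$ for which the product $\pi:=a_{(i,1)}a_{(i,-1)}$ does not depend on $i$. We write $a(\mathcal V):=\sum_{j\in\mathcal V}a_j$ and fix $T:=10^6$, $\chi:=4\cdot10^{-6}$ and $L:=2\cdot10^7$.

**Algorithm 2.** The following two procedures call each other.

$\mathrm{Lift}(q,\rho,a)$: Put $\sigma:=\rho/L$ and $r^0:=q$. For $l=0,\dots,L-1$, set
$$a^l_{(i,h)}:=a_{(i,h)}e^{h(r^l_i-q_i)/\rho},\qquad r^{l+1}:=r^l+\sigma\,\mathrm{Sign}(r^l,2\sigma,a^l).$$
Return $r^L$.

$\mathrm{Sign}(p,W,a)$:

1. If $\pi>1$, return for each $i$ the sign of a slot $(i,\pm1)$ of least weight. Otherwise, if $W\le1$, return the answer of a probe at $p$.
2. Put $q^0:=p$. For $k=0,\dots,T-1$, let $q^{k+1}$ be the projection of $\mathrm{Lift}(q^k,W/12,e^\chi a)$ onto the box $\{q\mid\|q-p\|_\infty\le9W\}$.
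3. Put $\bar q:=\frac1T\sum_{k<T}q^k$ and $\xi':=\mathrm{Sign}(\bar q,W/2,a)$.
4. Put $a'_{(i,h)}:=e^{-1}a_{(i,h)}$ if $h=\xi'_i$, and $a'_{(i,h)}:=e^2a_{(i,h)}$ otherwise.
5. Compute $\hat p:=\mathrm{Lift}(q^T,5W,a')$. Return the signs of $\hat p-p$, breaking ties arbitrarily.

Step 2 either lowers $m$ substantially or brings almost all the relevant weight to a common level. In the second case, one call at half the scale finds the signs of those slots.

**Proposition 1.** Let $R\ge3$, and suppose that $|u_j(p_0)|\le R$ for all $j$. Run $\mathrm{Sign}(p_0,2R,a)$ with all weights equal to $e^{-\lceil\ln2\nu\rceil}$. Then some probe halts.

Whatever the probes return, all probed points are within $56R$ of $p_0$ in the maximum norm, and the number of probes and other operations is $(\ln R)^{\mathcal O(\ln2\nu)}$. For each fixed $\vartheta>0$, this number is also at most $(2\nu)^{\mathcal O(1)}R^\vartheta$.

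For problem (1) we take $\alpha_{(i,h)}:=hc_i$, so that $m(p)=\|c-p\|_\infty$.

**Lemma 3.** Under Assumption A, a probe at any $p$ with $\|p-p_0\|_\infty\le56R$ can be carried out with $\mathcal O(\nu^4\ln(2\nu)\ln R)$ Newton steps. If it halts, it has found a $\tau$-centered pair.

Combining these two statements gives the following theorem.

**Theorem 2.** Under Assumption A, a $\tau$-centered pair can be computed with $(\ln R)^{\mathcal O(\ln2\nu)}$ Newton steps and scalar operations, the latter including exponentials. For each fixed $\vartheta>0$, their number is also at most $(2\nu)^{\mathcal O(1)}R^\vartheta$, with an exponent depending only on $\vartheta$.

### 3.4 A lower bound

**Theorem 3.** Let $\mathcal Z=\mathbb R_+$ and $t_0>\tau$. Consider a deterministic method that is given $z_{t_0}^\star$, accesses $\mathcal A$ through exact scaled resolvents with arbitrary centers and metrics, and outputs the point $w$ of a $\tau$-centered pair. For some maximally monotone $\mathcal A$, it makes at least $\log_4\ln(t_0/\tau)-1$ calls.

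## 4 Semidefinite programming without a bound on the solution

The standard bounds for ellipsoid and interior-point methods involve the logarithm of the size of a solution. This can be exponential in the input length. In Khachiyan's example (see [12]), the constraints are
$$x_1\ge2,\qquad\begin{pmatrix}1&x_k\\x_k&x_{k+1}\end{pmatrix}\succeq0\quad(1\le k<n),$$
and they force $x_n\ge2^{2^{n-1}}$. Proposition 1 removes this dependence when accuracy is measured relative to the diagonal.

Let $\mathcal L$ be a subspace of the symmetric $n\times n$ matrices, given by rational equations. Inhomogeneous equations are covered by adding one diagonal entry. Let $\operatorname{Diag}X$ be the diagonal part of $X$, let $\varepsilon\in(0,1)$ be rational, and let $\ell\ge n$ be the binary length of $(\mathcal L,\varepsilon)$.

**Theorem 4.** Each of the following tasks can be performed by a randomized Turing machine in time $\ell^{\mathcal O(\ln2n)}$, with success probability at least $1/2$.

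(a) If $\mathcal L$ contains some $X\succ0$ with $X\succeq\varepsilon\operatorname{Diag}X$, find a positive definite matrix in $\mathcal L$.

(b) If $\mathcal L$ contains some $X\succeq0$ with positive diagonal, find $X\in\mathcal L$ with $X+\varepsilon\operatorname{Diag}X\succ0$.

The output has the form $\sum_k2^{e_k}B_k$, with rational $B_k\in\mathcal L$ and integers $e_k$ of polynomial length. The machine either returns a correct output or reports failure.

Part (b) applies to every strictly feasible program, and the linear equations hold exactly. Khachiyan's example satisfies (a) with $\varepsilon=1/2$, as the choice $x_{k+1}=4x_k^2$ shows.

## 5 Discussion

The $\mathcal O(\sqrt\nu\ln(1/\varepsilon))$ bound for general barriers is due to Nesterov and Nemirovskii [3]. It was extended to nonsmooth objectives in [2] and to general monotone operators in [1]. Cutting-plane methods for monotone operators [4] use a weaker oracle, and their cost is also linear in $\ln(1/\varepsilon)$. Superlinear rates for generalized Newton methods are classically local and require regularity at the solution [5]. We know of no earlier global doubly logarithmic bound, polynomial in $\nu$, for arbitrary monotone operators. Our schemes leave the neighborhood of the central path, so the lower bounds for path-following methods in [10] do not apply to them.

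Algorithm 1 uses the volume argument of the center-of-gravity method. Its closest relative is the query-efficient algorithm of Chen, Li and Yannakakis [6] for max-norm contractions. What is new here is the use of (5) to turn a generalized Newton step into a cut in logarithmic coordinates, and the choice of query that removes an $\Omega(1/\sqrt\nu)$ fraction of the volume.

The pattern of Algorithm 2, with many easier calls and one call of full difficulty, comes from Parys's algorithm for parity games [7]. Recursive search over the logarithms of a diagonal scaling also underlies the recent strongly polynomial algorithm for linear programming [8], which was refined in [9]. As described in [9], that algorithm builds on a 2026 search for max-norm contractions by Soleymani and Farina. We claim no priority for this kind of search, and prove Proposition 1 because we need a black-box statement. A polynomial version of it would make Theorem 2 polynomial in $\nu$ and $\ln R$, and Theorem 4 polynomial in $\ell$. We have not verified that the searches in [8, 9] provide one.

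Large solutions of semidefinite programs are studied in [11, 12, 13], and their connection with stochastic games in [15]. Theorem 4 does not decide exact semidefinite feasibility, because it does not cover matrices that stay nearly singular under every diagonal scaling.

Theorem 3 concerns centered pairs. We do not know whether an $\varepsilon$-solution can always be found with a number of resolvent calls that is polynomial in $\nu$ and independent of $\varepsilon$.

## 6 Appendix: The proofs of technical results

### 6.1 The proof of Lemma 1: Centered pairs

(a) Let $X:=\operatorname{diag}(x)$. The matrix $X^{-1}B\nabla^2F(w)^{-1}B^\top X^{-1}$ is an orthogonal projector. Hence $\|B^\top y\|_w^*\le\|xy\|\le(\sqrt\nu+1)t$. Since $y>0$, every $z\in\mathcal Z$ satisfies $\langle B^\top y,w-z\rangle\le\langle x,y\rangle\le\frac54\nu t$.

(b) Put $\zeta':=t^{-1}V^{-1}BQ^{-1}\zeta$. Then $\|\zeta'\|\le\delta$ and $tB^\top V^{-1}\zeta'=\zeta$. By (4),
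$$x=v(\mathbf 1+d),\qquad y=(t/v)(\mathbf 1-d+\zeta')\tag{6}$$
is a pair. Applying (3) to this pair and the exact one gives $\|d-\bar d\|^2\le\langle d-\bar d,\zeta'\rangle$, so $\|d-\bar d\|\le\delta$. If $\|d\|\le2/5$, then $x>0$ and
$$\|xy/t-\mathbf 1\|=\|-d^2+(\mathbf 1+d)\zeta'\|\le0.16+1.4\delta<1/4.$$

(c) By (3), $\sum_i(\tau x_i/x^\star_{\tau,i}+x^\star_{\tau,i}y_i)\le\frac94\nu t_0$. All terms are positive, and $y_i\ge3t_0/(4x_i)$. Thus $x_i/x^\star_{\tau,i}\le\frac94\nu t_0/\tau$ and $x^\star_{\tau,i}/x_i\le3\nu$. ∎

### 6.2 The proof of Lemma 2: The key estimate

By (6), the exact step gives the pair $(\kappa e^p(\mathbf 1+\bar d),\ \kappa\tau e^{-p}(\mathbf 1-\bar d))$. Compare it with $(e^c,\tau e^{-c})$ in (3):
$$\sum_i\big(\kappa(1+\bar d_i)-e^{u_i}\big)\big(\kappa(1-\bar d_i)-e^{-u_i}\big)\ge0.$$
Expanding and dividing by $\kappa$ gives (5).

With $\psi_i:=2\cosh u_i-2$, we have $(2\sinh u_i)^2=\psi_i^2+4\psi_i$. This gives the gradient bound. For $\kappa=1$, inequality (5) implies $\|\bar d\|\le\|\nabla\Psi(u)\|$, which is below $0.21$ if $\Psi(u)\le1/100$. ∎

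### 6.3 The proof of Theorem 1: The number of Newton steps

Put $\eta:=10^{-5}/\sqrt\nu$. We show that $K$ always contains the Euclidean ball of radius $\eta$ around $c$, and that each iteration that does not stop deletes at least a fraction $1/(220\sqrt\nu)$ of its volume.

*Optimality conditions.* The objective in Step 1 is smooth. It is coercive, being at least $\frac34\mathbb E\ln(\Psi+\omega)$. At a minimizer,
$$\mathbb Eg=0,\qquad\mathbb E\theta\ge1/4,\qquad\text{and}\qquad\mathbb E\theta=1/4\ \text{ if }\ \omega>\omega_0.\tag{7}$$

*Lipschitz bounds.* Lemma 2 gives $\|\nabla\Psi\|\le\Psi+2\sqrt\Psi$, so $\|g\|\le1+\omega^{-1/2}\le41$. Hence $\ln\theta$ is $41$-Lipschitz. The Jacobian of $g$ is $\nabla^2\Psi/(\Psi+\omega)-gg^\top$, a difference of positive semidefinite matrices. Since $\|\nabla^2\Psi\|\le\Psi+2$, their norms are at most $3200$ and $41^2$. Therefore, for $\|c'-c\|\le\eta$,
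$$0.999\le\theta(c)/\theta(c')\le1.001,\qquad\|g(c')-g(c)\|\le0.032/\sqrt\nu.\tag{8}$$

*Step 2.* If the algorithm does not stop, Lemma 2 gives $\Psi(c-p)>1/100=16\omega_0$. Thus $\theta(c)<1/17$, and by (8) no point of the ball is deleted. Since $\theta\le1$ and $\mathbb E\theta\ge1/4$, at least a fraction $1/7$ of $K$ has $\theta\ge1/8$.

*Step 3.* Divide (5) by $\Psi+\omega$ and use $\omega\le\nu\kappa$:
$$\langle\bar d,g(c)\rangle\ge1-2\theta(c)+\theta(c)\|\bar d\|^2/\nu .$$
We have $\|\bar d\|^2\ge\frac34\|d\|^2-3\delta^2$. With (8), every $c'$ in the ball satisfies
$$\langle d,g(c')\rangle\ge1-2\theta(c')-0.002+0.74\,\theta(c')\lambda^2-3\delta^2-41\delta-0.032\lambda\ge h(c').$$
So the ball survives. By (7),
$$\mathbb E\big[h-\langle d,g\rangle\big]=0.45+\lambda^2/8-0.04\lambda\ge(1+\lambda^2)/10,$$
while pointwise
$$h-\langle d,g\rangle\le1+\lambda^2/2+41\sqrt\nu\lambda\le22\sqrt\nu(1+\lambda^2).$$
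Hence $h-\langle d,g\rangle$ is positive on at least a fraction $1/(220\sqrt\nu)$ of $K$.

The initial volume is $(2R+2)^\nu$, and the ball contains a cube of side $2\cdot10^{-5}/\nu$. This bounds the number of iterations as claimed. Lemma 1 gives the remaining statements. ∎

### 6.4 The proof of Proposition 1: The recursive search

We prove the following claim by induction on $\max\{0,\lceil\log_2W\rceil\}$, assuming throughout that no probe halts.

*Claim. If $a(\mathcal V(p,36W))\le1$, then $\mathrm{Sign}(p,W,a)$ is correct on $\mathcal V(p,W)$.*

If $\pi>1$, each slot of $\mathcal V(p,W)$ has weight at most $1$, so the opposite slot is strictly heavier. If $W\le1$, the probe is correct. Otherwise all recursive calls have scale at most $W/2$, and the claim applies to them.

*The procedure Lift.* Clearly $\|r^l-q\|_\infty\le\rho$. With $\mu:=a(\mathcal V(q,3\rho))$, we show that
$$m(r^L)\le m(q)+\rho(\mu-1+\chi).\tag{9}$$
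Since $72\sigma\le\rho$, we have $\mathcal V(r^l,72\sigma)\subseteq\mathcal V(q,3\rho)$. Put $m_*:=m(q)+\rho\ln\mu$.

Suppose that $m(r^l)\ge m_*+72\sigma$. Then each $j\in\mathcal V(r^l,72\sigma)$ has
$$a^l_j=a_je^{(u_j(q)-u_j(r^l))/\rho}\le a_j/\mu .$$
The claim applies, so the returned signs are correct on $\mathcal V(r^l,2\sigma)$. It follows that $m(r^{l+1})\le m(r^l)-\sigma$.

In the opposite case, $m(r^{l+1})\le m_*+73\sigma$. By induction on $l$, we get $m(r^L)\le\max\{m(q)-\rho,\ m_*+73\sigma\}$. This implies (9), because $\ln\mu\le\mu-1$ and $73/L\le\chi$.

*Step 2 of Sign.* Write $\mathcal V:=\mathcal V(p,36W)$, $m:=m(p)$ and $m_k:=m(q^k)$. For every $q$ in the box,
$$m(q)\ge m-9W\qquad\text{and}\qquad\mathcal V(q,18W)\subseteq\mathcal V.\tag{10}$$
Hence $A_k:=a(\mathcal V(q^k,W/4))\le1$. A slot whose value is increased by the projection has value at most $m-9W$ afterwards. With (9), this gives
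$$m_{k+1}\le\max\Big\{m_k+\tfrac W{12}(A_k-1+3\chi),\ m-9W\Big\}.\tag{11}$$
Since $3\chi T=12$, we obtain $m_T\le m_k+W$ for all $k\le T$. We now show that $m(\hat p)<m-W$.

*Case 1: $m_k\le m-8W$ for some $k$.* Then $m(\hat p)\le m_T+5W\le m-2W$.

*Case 2: $m_k>m-8W$ for all $k$.* The first term in (11) is then always the larger one. Summing gives $\sum_{k<T}(1-A_k)\le108$.

For $j\in\mathcal V$, let $f_j$ be the fraction of indices $k<T$ with $j\notin\mathcal V(q^k,W/4)$. Then $\sum_{j\in\mathcal V}a_jf_j\le108/T$. Call $j$ *good* if $f_j\le1/150$. The other slots of $\mathcal V$ have total weight at most $16200/T<1/60$.

For a good slot, $m_k-u_j(q^k)\le W/4$ except for a fraction $1/150$ of the indices. It is always at most $W/4+36W$, since the box has diameter $18W$. By convexity of $m(\cdot)$,
$$m(\bar q)-u_j(\bar q)\le W/4+36W/150<W/2.$$
By (10) and the claim, $\xi'$ is correct on all good slots. Thus $a'(\mathcal V)\le e^{-1}+e^2/60<1/2$. Now (9) and (10) give
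$$m(\hat p)\le m+W+5W(-\tfrac12+\chi)<m-W.$$

In both cases, every $j=(i,h)\in\mathcal V(p,W)$ has $u_j(\hat p)<u_j(p)$. This means $h(\hat p_i-p_i)>0$, and the claim follows.

*Halting.* In the initial call the total weight is at most $1$, and $\mathcal V(p_0,2R)$ contains all slots. No sign vector is correct on this set, so some probe must halt.

*Cost.* A call at $(p,W)$ makes its subcalls within $14W$ of $p$, at scale at most $W/2$. Thus all points lie within $28\cdot2R$ of $p_0$, and the depth is at most $s:=\lceil\log_22R\rceil$.

One subcall keeps $\pi$ unchanged. The other $C:=(T+1)L$ subcalls multiply $\pi$ by at least $e^{2\chi}$, which can happen at most $D=\mathcal O(\ln2\nu)$ times along a branch. For any $\vartheta\in(0,1]$, the number of calls is therefore at most
$$(s+1)\sum_{i\le D}\binom siC^i\le(s+1)(C/\vartheta)^D(1+\vartheta)^s.$$
Taking $\vartheta=1/s$, or $\vartheta$ a small constant, gives the two bounds. Each call does $\mathcal O(\nu)$ further operations if the weights are stored by their logarithms. ∎

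### 6.5 The proof of Lemma 3: Probes from damped steps

Put $G:=40\nu^2$, $\sigma:=1/(16G^2)$ and $N:=\lceil(2/\sigma)\ln(10^4\nu)\rceil$. A *trial at level $\kappa$* starts from $p^0:=p$. For $l<N$, it takes the step at $[p^l,\kappa]$, aborts if $\|d\|>2G$, and otherwise sets $p^{l+1}:=p^l+\sigma d$. Write $\Psi_l:=\Psi(c-p^l)$.

*Progress of a trial.* If the step does not abort, then $\sigma\|d\|_\infty\le1/2$, and Taylor's formula gives
$$\Psi_{l+1}\le\Psi_l-\sigma\langle d,\nabla\Psi(c-p^l)\rangle+\sigma^2\|d\|^2(\Psi_l+2).$$
By Lemma 2 and $2\delta\sqrt\Psi\le\Psi/8+8\delta^2$,
$$\langle d,\nabla\Psi(c-p^l)\rangle\ge\tfrac34\Psi_l-\omega_\kappa+\|\bar d\|^2-8\delta^2.$$
Also $\sigma\|d\|^2\le1/4$ and $2\sigma\|d\|^2\le\|\bar d\|^2+\delta^2$. With $\Omega:=2\omega_\kappa+18\delta^2\le3\nu\kappa$, we obtain $\Psi_{l+1}\le(1-\sigma/2)\Psi_l+(\sigma/2)\Omega$. Thus $\Psi_l\le\max\{\Psi_0,\Omega\}$, and a completed trial has
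$$\Psi_N\le\Psi_0/(10^4\nu)+\Omega.\tag{12}$$

*Aborted trials.* Inequality (5) and $\|\nabla\Psi\|\le\Psi+2$ give $\|\bar d\|\le(\Psi_l+2)/\kappa+\sqrt\nu$. If $\Psi_0\le G\kappa$, then $\Psi_l\le G\kappa$ throughout, and hence $\|d\|\le2G$. So an abort implies $\Psi_0>G\kappa$. Since $\Psi_0\le\nu e^{57R}$, the trial at level $2^{\lceil83R\rceil}$ completes.

*The probe.* First run the trial at level $1$. If it completes, take the step at $[p^N,1]$ and halt if $\|d\|\le2/5$. If this does not halt, then $\Psi_N>1/100$, and (12) gives $\Psi_0>90\nu$.

If the trial at level $1$ aborts, use bisection on the exponent to find a power of two $\kappa$ whose trial completes while the trial at $\kappa/2$ aborts. This takes $\mathcal O(\ln R)$ trials and gives $\Psi_0>20\nu^2\kappa$.

In both cases the completed trial satisfies $\Psi_N+2<\Psi_0/(3\nu)$, by (12). Hence
$$e^{m(p^N)}\le\Psi_N+2<e^{m(p)}/3 .$$
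So $m(p^N)<m(p)-1$, and the signs of $p^N-p$ are correct on $\mathcal V(p,1)$. ∎

### 6.6 The proof of Theorem 3: The lower bound

After scaling $\mathcal A$, assume $\tau=1$ and $t_0=e^{2R}$. For an interval $I=[\alpha,\beta]$, put
$$\mathcal R(I):=[e^\alpha,e^\beta]\times[e^{-\beta},e^{-\alpha}].$$
An adversary keeps the graph of $\mathcal A$ fixed, except for an increasing arc between the lower left and upper right corners of $\mathcal R(I)$. Initially $I=[-R,R]$, and the fixed part lies on the diagonal. In particular, $z_{t_0}^\star=e^R$.

A resolvent call returns the intersection of the graph with a line $x+Dy=r$, where $D>0$. Every positive point of this line has $x\in[r/2,r]$ or $y\in[r/(2D),r/D]$.

If $|I|\ge6$, take three subintervals of length $|I|/4$, separated by gaps of length $|I|/8>\ln2$. The line misses the rectangle of at least one of them. The adversary makes this the new interval and joins the old corners to the new ones by segments. The answer now lies on the fixed part of the graph.

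After $k\le\log_4(2R)-1$ calls, we still have $|I|\ge4$. The arc can be completed through $(e^c,e^{-c})$ for any $c\in I$. By monotonicity, a $1$-centered pair then has $|\ln w-c|\le\ln(4/3)$. Some choice of $c$ therefore makes the output wrong. ∎

### 6.7 The proof of Theorem 4: Semidefinite programs

Part (b) follows by applying (a), with accuracy $\varepsilon/2$, to the subspace $\{X+\varepsilon\operatorname{Diag}X\mid X\in\mathcal L\}$. We prove (a), assuming $n\ge2$.

*The hidden numbers.* For $0<\beta<1$, let $\mathcal K(\beta):=\{X\in\mathcal L\mid X\succeq\beta\operatorname{Diag}X\}$.

We use the following bound of Porkolab and Khachiyan [11]. A feasible system of linear inequalities with $l$-bit integer coefficients, in a positive semidefinite matrix $Y$ of order $n$, has a solution with $\ln\|Y\|\le l\,n^{\mathcal O(n^2)}$. Apply it to $Y=X-\varepsilon\operatorname{Diag}X$ with $X\in\mathcal L$ and $Y_{ii}\ge1$. After scaling, we get $X^0\in\mathcal K(\varepsilon)$ with $e^{-R_0}\le X^0_{ii}\le1$, for a known integer $R_0=2^{\operatorname{poly}(\ell)}$.

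For $\beta\le\varepsilon$, define
$$\phi(\beta):=\max_{X\in\mathcal K(\beta)}\Big\{\sum_i\ln X_{ii}-\operatorname{tr}X\Big\}.$$
This function is nonincreasing, with values in $[-n(R_0+1),-n]$. By scaling, every maximizer has trace $n$.

Let $N$ be the least power of two with $N\ge2nR_0$, and put $\gamma:=\varepsilon/(4N)$. Split $[\varepsilon/4,3\varepsilon/4]$ into $N$ intervals $[\beta-\gamma,\beta+\gamma]$ and choose one uniformly at random. With probability at least $1/2$,
$$\phi(\beta-\gamma)-\phi(\beta+\gamma)\le1.\tag{13}$$
Assume (13), and let $X^\pm$ be maximizers for $\beta\pm\gamma$.

The matrix $X^0$ is strictly feasible, so the problem for $\beta-\gamma$ has a Lagrange multiplier $S\succeq0$. Put $x_i:=X^+_{ii}$ and $s_i:=1/X^-_{ii}+\gamma S_{ii}$. Stationarity at $X^-$ reads
$$\sum_is_iX_{ii}+\langle S,X-\beta\operatorname{Diag}X\rangle=\operatorname{tr}X\qquad\text{for all }X\in\mathcal L.\tag{14}$$
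Taking $X=X^+$ gives $\sum_ix_is_i\le n$. The ratios $r_i:=x_i/X^-_{ii}$ therefore satisfy $\sum_ir_i\le n$, and (13) gives $\sum_i\ln r_i\ge-1$. Hence $\sum_i(r_i-1-\ln r_i)\le1$, and so
$$e^{-2}\le r_i\le x_is_i\le n.\tag{15}$$

We apply Proposition 1 with $\nu=n$, $p_0=0$, $\alpha_{(i,1)}=\log_2x_i$ and $\alpha_{(i,-1)}=\log_2s_i$. Since $x_i\le n$ and $\sum_i\ln x_i\ge-nR_0$, inequality (15) allows us to take $R=2^{\operatorname{poly}(\ell)}$.

*Scaled subproblems.* Let $v\in\mathbb R^n$ have entries that are powers of $4$, with exponents of polynomial length. Let $\mathcal B(v)$ be the set of matrices $Y_{ij}=X_{ij}/\sqrt{v_iv_j}$ with $X\in\mathcal L$ and all $|Y_{ij}|\le1$. We need to optimize over this set in polynomial time.

Order the positions $(i,j)$, $i\le j$, by increasing $v_iv_j$. Greedily select positions whose entries form a coordinate system on $\mathcal L$. Every other entry of $X$ is a combination of earlier selected entries, with rational coefficients of polynomial length. In terms of $Y$, these coefficients are multiplied by powers of two that are at most $1$. They can thus be approximated to polynomially many bits in polynomial time.

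In the selected coordinates, $\mathcal B(v)$ lies in the unit cube and contains a ball of radius $2^{-\operatorname{poly}(\ell)}$ around $0$. The ellipsoid method [14] maximizes a concave Lipschitz function over such a body in polynomial time, given approximate evaluations and an approximate membership test. Shrinking toward $0$ makes the computed point feasible. For each objective $f$ below, we obtain $Y\in\mathcal B(v)$ and a rational $\lambda$ with
$$\max_{\mathcal B(v)}f-\eta\le\lambda\le f(Y),\qquad\eta:=\gamma/(10^6n^2).$$
The corresponding matrix $X$ has the form stated in the theorem.

*The probe at $p$.* Put $v_i:=4^{\lceil p_i/2\rceil}$ and $\hat v_i:=\min\{v_i,1\}$.

1. Maximize $\lambda_{\min}(Y)$ over $\mathcal B(v)$. If $\lambda>0$, halt and output $X$.
2. For each $i$ with $v_i\le1$, maximize $\min\{Y_{ii}-1/8,\ \lambda_{\min}(Y-\beta\operatorname{Diag}Y)\}$ over $\mathcal B(\hat v)$, and set $\xi_i:=1$ if $\lambda\ge-\eta$. Set all remaining signs to $-1$.

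To verify the probe, put $\Gamma:=2^{m(p)}$. Then $x_j\le\Gamma v_j$ and $s_jv_j\le4\Gamma$ for all $j$.

Suppose that $\Gamma\le30n$. By (15), the scaled version of $X^+/\Gamma$ lies in $\mathcal B(v)$ and has least eigenvalue at least $\varepsilon/(16e^2\Gamma^2)>\eta$. So the probe halts. Now let $\Gamma>30n$.

If $(i,1)\in\mathcal V(p,1)$, then $x_i\ge\Gamma v_i/8$. Since $x_i\le n$, this gives $v_i<1$. The scaled version of $X^+/\Gamma$ lies in $\mathcal B(\hat v)$ and has nonnegative objective value in Step 2. Hence $\xi_i=1$.

If $(i,-1)\in\mathcal V(p,1)$, then $s_iv_i\ge\Gamma/2$. Suppose that $\xi_i=1$. Then some $X\in\mathcal L$ satisfies
$$X_{ii}\ge v_i/9,\qquad X-\beta\operatorname{Diag}X\succeq-\eta\operatorname{diag}(\hat v),\qquad\operatorname{tr}X\le n.$$
Since $\beta\le3/4$, also $X_{jj}\ge-4\eta v_j$ for all $j$. Using $S_{jj}\le s_j/\gamma$ in (14), we get
$$\Gamma/18\le s_iv_i/9\le n+(4\eta+\eta/\gamma)\,4n\Gamma\le n+\Gamma/50.$$
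This contradicts $\Gamma>30n$, so $\xi_i=-1$.

The probe is therefore valid whenever (13) holds, and Proposition 1 shows that it eventually halts. If the search returns without halting, we report failure.

The recursion has polynomial depth. Each level multiplies the denominators of the points and of the logarithms of the weights by at most a constant, so all numbers have polynomial length. The total time is $(\ln R)^{\mathcal O(\ln2n)}\operatorname{poly}(\ell)=\ell^{\mathcal O(\ln2n)}$. ∎
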